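# Cdh descent for 𝔸¹-invariant localizing invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a field of exponential characteristic $e$. We prove that every finitary $\mathbb A^1$-invariant localizing invariant of dg categories over $k$ satisfies cdh descent after inverting $e$. On commutative rings it then ignores both nilpotents and derived structure. No truncation hypothesis is needed. It follows that, over a perfect field and with $e$ inverted, the noncommutative motive of any singular variety is built from motives of smooth projective varieties. We also extend the Gysin triangle of Tabuada and Van den Bergh to local complete intersections, and show that inverting $e$ is necessary over imperfect fields.

## 1. Introduction

Let $k$ be a field. Put $e=1$ in characteristic $0$ and $e=p$ in characteristic $p$. Let $\mathrm{Cat}_k$ be the $\infty$-category of small dg categories over $k$ up to Morita equivalence. An **invariant** is a functor $E:\mathrm{Cat}_k\to\mathcal T$, with $\mathcal T$ presentable and stable, such that:

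- (I1) $E$ sends exact sequences to cofiber sequences;
- (I2) $E(\mathcal C)\to E(\mathcal C\otimes k[t])$ is an equivalence for all $\mathcal C$;
- (I3) $E$ preserves filtered colimits;
- (I4) $e$ acts invertibly on the values of $E$.

Condition (I4) is empty in characteristic $0$. The universal functor satisfying (I1)–(I3) is the noncommutative motive $\mathrm U:\mathrm{Cat}_k\to\mathrm{Mot}(k)$ of [Ta]. For a dg algebra or a quasi-compact quasi-separated (qcqs) scheme $X$, write $E(X)=E(\mathrm{Perf}\,X)$.

### What was known

Tabuada and Van den Bergh [TV] showed that (I1) and (I2) control $E$ on *smooth* schemes. They constructed a Gysin triangle for smooth pairs. They deduced [TV, Thm. 2.1] that, for $k$ perfect and under (I4), the value of $E$ on a smooth scheme lies in the thick subcategory generated by its values on smooth projective schemes.

On singular schemes, descent was first proved one invariant at a time. For homotopy $K$-theory $KH$, nil-invariance and excision are due to Weibel [We]. Cdh descent is due to Haesemeyer [Ha] in characteristic $0$ and to Cisinski [Ci] in general. For periodic cyclic homology see [CHSW].

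The best general result is due to Land and Tamme [LT]. They prove nil-invariance, excision and cdh descent for localizing invariants that are *truncating*, meaning that $E(A)\simeq E(H_0A)$ for all connective associative $A$. This is an additional hypothesis. It is not a formal consequence of (I1)–(I3): Efimov [Ef] showed that over the base $\mathbb Q[x]$ the functor $\mathrm U$ is not truncating.

### What is new

**Theorem A.** *Let $E$ be an invariant over a field $k$.*

1. *$E(R)\to E(H_0R)$ is an equivalence for every connective commutative dg $k$-algebra $R$, and for every simplicial commutative $k$-algebra.*
2. *$E(X)\to E(X_{\rm red})$ is an equivalence for every qcqs $k$-scheme $X$.*
3. *$E$ satisfies cdh descent on qcqs $k$-schemes. In particular, let $Z\subset X$ be closed and let $\pi:X'\to X$ be proper and an isomorphism over $X\setminus Z$, both finitely presented. Then*
$$E(X)\simeq E(X')\times_{E(\pi^{-1}Z)}E(Z).$$
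4. *If $E$ takes values in spectra, it sends Milnor squares of commutative $k$-algebras to cartesian squares.*

The theorem applies to $\mathrm U[1/e]$, and to $KH(\mathcal C\otimes-)[1/e]$ for an *arbitrary* dg category $\mathcal C$. The classical proof of nil-invariance lifts idempotents and invertible matrices. It does not apply to the latter example, because objects of $\mathcal C$ can have obstructed deformations. To my knowledge, (2) was not known for these invariants even for general Artinian local $\mathbb C$-algebras.

**Corollary B.**

1. *Let $k$ be perfect and $X$ of finite type over $k$. Then $E(X)$ lies in the thick subcategory generated by the $E(Y)$ with $Y$ smooth and projective. In particular, $\mathrm U(X)[1/e]$ is dualizable in $\mathrm{Mot}(k)[1/e]$.*
2. *Let $F$ be a spectrum-valued functor satisfying only (I1) and (I3). Then Theorem A holds for $F/\ell$, for every prime $\ell$ invertible in $k$. In characteristic $p$ it holds for $F[1/p]$.*

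The method also handles unbounded algebras. A **finite tower** is a free graded-commutative algebra $R=k[v_1,\dots,v_N]$, with generators of arbitrary degrees and a differential satisfying $dv_i\in k[v_1,\dots,v_{i-1}]$. Setting the odd variables to zero in the $dv_i$ gives polynomials in the even variables. Let $Z(R)$ be the ordinary affine scheme they define, with the grading forgotten.

**Theorem C.** *For every finite tower $R$,*
$$E(R)\oplus\Sigma E(R)\simeq E(Z(R))\oplus \Sigma E(Z(R)).$$
*In characteristic $0$, the motive of every commutative dg algebra therefore lies in the localizing subcategory of $\mathrm{Mot}(k)$ generated by smooth projective varieties.*

Write $\mathrm{Coh}$ for the bounded derived category of coherent sheaves.

**Theorem D.** *Let $k$ be perfect, $X$ smooth of finite type, and $Z\subset X$ a closed local complete intersection, possibly non-reduced. Then*
$$E(\mathrm{Coh}\,Z)\to E(X)\to E(X\setminus Z)$$
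*is a cofiber sequence.*

For smooth $Z$ this is [TV, Thm. 1.8]. The $K$-theoretic analogue is Quillen's localization theorem. Brown and Walker [BW] proved the analogue for periodic cyclic homology, and noted that the proof in [TV] does not extend.

**Proposition E.** *Let $k$ be imperfect of characteristic $p$ and let $a\in k\setminus k^p$. Then*
$$\mathrm U\big(k[x]/(x^p-a)^2\big)\to \mathrm U\big(k[x]/(x^p-a)\big)$$
*is not an equivalence. So (I4) cannot be omitted from Theorem A.*

I do not decide whether Theorem A(1) holds for noncommutative algebras, or whether (I4) is needed over perfect fields.

### Idea of the proof

The main point is Theorem A(1), and its proof uses no connectivity estimates. We show that an invariant defined over an exterior algebra $k[\varepsilon]$ vanishes if it vanishes after setting $\varepsilon=0$ (§3). Combined with principalization of ideals, this shows that the terms of a differential involving odd variables can be scaled to zero without changing $E$ (§4). What remains is a graded algebra, which (I2) contracts. Once $E$ ignores derived structure, a singular scheme can be replaced, up to a retract, by its preimage in an embedded resolution (§§5–6).

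## 2. Equivalences and covers

Degrees are homological. A *cdga* is a graded-commutative dg $k$-algebra, possibly unbounded, in which odd elements square to zero. Tensor products are derived. Fiber products of schemes are ordinary unless stated otherwise.

For a cdga $R$, let $\mathrm{Cat}_R$ be the $\infty$-category of small idempotent-complete stable $R$-linear categories; see [HSS]. An *$R$-invariant* is a functor on $\mathrm{Cat}_R$ satisfying (I1)–(I4). We use the following standard facts.

- Given $R\to S$, an $R$-invariant restricts to an $S$-invariant. If $G$ is an $S$-invariant and $\mathcal B\in\mathrm{Cat}_S$, then $G(\mathcal B\otimes_R-)$ is an $R$-invariant. Cofibers of maps of $R$-invariants are $R$-invariants.
- *Additivity.* A cofiber sequence $F'\to F\to F''$ of $R$-linear functors gives $G(F)=G(F')+G(F'')$. In particular, $K_0(R)$ acts on each $G(\mathcal B)$.
- On qcqs schemes, invariants satisfy localization, étale excision with supports and Nisnevich descent. They turn cofiltered limits with affine transition maps into colimits [TT].

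**Definition 2.1.** An $R$-linear functor is an **$R$-equivalence** if every $R$-invariant inverts it. We apply this term to maps of algebras through $\mathrm{Perf}$. A finite family of cdga maps $\{R\to S_j\}$ is a **cover** if every $R$-invariant that vanishes on all $S_j$-linear categories, for all $j$, is zero.

To verify a cover it suffices to prove $G(R)=0$ for each such $G$, since one can then replace $G$ by $G(\mathcal B\otimes_R-)$. Given $R\to S$, every $S$-equivalence is an $R$-equivalence.

**Lemma 2.2.**

(a) *Covers are stable under composition and base change. If $R\to S$ is an $R$-equivalence, it is a cover.*

(b) *Let $\{R\to S_j\}$ be a cover and $F:\mathcal C\to\mathcal D$ an $R$-linear functor. If each $F\otimes_RS_j$ is an $S_j$-equivalence, then $F$ is an $R$-equivalence.*

*Proof.* (a) Composition is immediate. For base change along $R\to R'$, let $G$ be an $R'$-invariant vanishing on all $R'\otimes_RS_j$-linear categories. Then the $R$-invariant $G(R'\otimes_R-)$ vanishes on all $S_j$-linear categories, so $G(R')=0$. The last assertion follows from $G(R)\simeq G(S)$.

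(b) Given an $R$-invariant $G$, the functor $\mathcal B\mapsto\operatorname{cofib}G(F\otimes_R\mathcal B)$ is an $R$-invariant. It vanishes on $S_j$-linear $\mathcal B$, because $F\otimes_R\mathcal B=(F\otimes_RS_j)\otimes_{S_j}\mathcal B$. Hence it is zero. ∎

**Lemma 2.3.**

(a) *Let $A=\bigoplus_{n\ge0}A_n$ be a dg $R$-algebra with an additional grading, called weight, with $R$ in weight $0$. Then $A_0\to A$ is an $R$-equivalence.*

(b) *Let $A$ be a cdga with zero differential, generated over $k$ by finitely many elements of positive weight and nonnegative degree. Then $k\to\mathrm{REnd}_A(k)$ is a $k$-equivalence.*

*Proof.* Part (a) is classical; see [TV, Lemma 6.6]. The map $A\to A[t]$ sending $a\in A_n$ to $at^n$ is a homotopy between the identity and the projection to $A_0$. This does not use (I4).

In (b), each $\mathrm{Tor}^A_n(k,k)$ is finite-dimensional. So $\mathrm{REnd}_A(k)$ is modelled by the weightwise dual of the reduced bar construction, and (a) applies to this model. ∎

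Put $K=k[u^{\pm1}]$ with $|u|=2$.

**Lemma 2.4.** *Every $k$-invariant satisfies $G(K)\simeq G(k)\oplus\Sigma G(k)$. Hence $k\to K$ is a cover.*

*Proof.* The kernel of the localization $\mathrm{Perf}\,k[u]\to\mathrm{Perf}\,K$ is generated by the module $k$. Lemma 2.3 gives a cofiber sequence $G(k)\to G(k[u])\to G(K)$, with $G(k[u])\simeq G(k)$. The first map is induced by the object $k=\mathrm{cone}(\Sigma^2k[u]\to k[u])$. It is zero by additivity. ∎

**Lemma 2.5.** *Assume $\operatorname{char}k=p$. Let $R\to S$ be a map of cdgas such that $S$ is a perfect $R$-module of class $p^n\in K_0(R)$. Suppose that the $S$-algebra $S\otimes_RS$ has a nonnegative weight grading with weight-zero part $S$. Then $R\to S$ is an $R$-equivalence.*

*Proof.* Extension followed by restriction of scalars gives a composite $G(R)\to G(S)\to G(R)$ equal to $p^n$, which is invertible. So $R\to S$ is a cover. Its base change $S\to S\otimes_RS$ is an $S$-equivalence by Lemma 2.3(a). Apply Lemma 2.2(b). ∎

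The lemma applies to a purely inseparable field extension $L/k'$ of degree $p$, since $L\otimes_{k'}L=L[w]/w^p$. By (I3), $k\to k^{\rm perf}$ is a $k$-equivalence. Theorems A and C can therefore be proved after base change to $k^{\rm perf}$. **From now until §8, $k$ is perfect.**

**Lemma 2.6.** *Let $P$ be a smooth integral $k$-algebra and $I_1,\dots,I_m$ nonzero ideals. There are a proper map $\pi:Y\to\operatorname{Spec}P$ and a perfect complex $Q$ on $Y$ such that:*

- *$Y$ is smooth and each of its components dominates $\operatorname{Spec}P$;*
- *each $I_j\mathcal O_Y$ is invertible, and the union of their zero loci is a strict normal crossings (snc) divisor;*
- *the class of $\pi_*Q$ is a unit in $K_0(P)[1/e]$.*

*Consequently $G(P)$ is a retract of $G(Y)$ for every $P$-invariant $G$. If $Y=\bigcup\operatorname{Spec}O_j$ is a finite affine open cover, then $\{P\to O_j\}$ is a cover.*

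*Proof.* In characteristic $0$, apply Hironaka's principalization to $I_1\cdots I_m$ and take $Q=\mathcal O_Y$.

In characteristic $p$, first blow up $I_1\cdots I_m$. For each prime $\ell\ne p$, Gabber's theorem [IT, Thm. 2.1] gives a projective alteration of this blow-up, of degree prime to $\ell$, with smooth source and snc preimage of the exceptional divisor. As in [TV], choose finitely many such alterations whose degrees have greatest common divisor a power of $p$. Let $Y$ be their disjoint union. Choose $Q$ to be a sum of shifts of structure sheaves of components, such that the rank of $\pi_*Q$ is this power of $p$.

In both cases $[\pi_*Q]$ is a unit in $K_0(P)[1/e]$, since classes of rank zero are nilpotent. The projection formula $\pi_*(Q\otimes\pi^*F)\simeq F\otimes\pi_*Q$ gives the retraction. The last assertion follows by Zariski descent on $Y$. ∎

## 3. Killing an odd variable

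Let $\Lambda=k[\varepsilon]$ be the exterior algebra on a generator of degree $-1$, with zero differential.

**Proposition 3.1.** *The augmentation $\Lambda\to k$ is a cover.*

*Proof in characteristic $0$.* Let $\Lambda[z]$ be the cdga with $|z|=0$ and $dz=\varepsilon$. It is the de Rham complex of the affine line, so the $\Lambda$-algebra map $\Lambda[z]\to k$, $z\mapsto 0$, is a quasi-isomorphism.

*Step 1: a compactification.* Let $\mathcal P$ be the $\Lambda$-linear dg category with objects $0$ and $1$, both with endomorphism algebra $\Lambda$, with $\mathcal P(1,0)=0$, and with
$$\mathcal P(0,1)=\Lambda s\oplus\Lambda x,\qquad |s|=|x|=0,\qquad ds=0,\qquad dx=\varepsilon s.$$
This is a twisted form of the Kronecker quiver of $\mathbb P^1$.

The category $\mathcal P$ is obtained from the $\Lambda$-linear arrow category on $s$ by freely attaching the cell $x$. Attaching a cell and inverting a morphism are both homotopy pushouts, so they commute. Inverting $s$ in the arrow category gives $\Lambda$, up to Morita equivalence. Hence $\mathcal P[s^{-1}]$ is Morita equivalent to $\Lambda[z]$, with $z=s^{-1}x$. We obtain an exact sequence in $\mathrm{Cat}_\Lambda$,
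$$\mathcal N\xrightarrow{\ \iota\ }\mathrm{Perf}\,\mathcal P\to\mathrm{Perf}\,k,\tag{1}$$
where $\mathcal N$ is the thick subcategory generated by $\mathrm{cone}(s)$.

Define $\rho:\mathcal P\to\Lambda$ by $s\mapsto0$ and $x\mapsto1$. The inclusion of the object $0$ is a section of $\rho$.

*Step 2: $G(\rho\iota)=0$ for every $\Lambda$-invariant $G$.* Let $\lambda$ be a closed polynomial variable of degree $0$. Let $W$ be the free graded $\Lambda[\lambda]$-module on elements $w_j$ ($j\in\mathbb Z$) of degree $0$, with
$$dw_j=(\lambda+j)\,\varepsilon\,w_{j-1}.$$
One should think of $w_j$ as $z^{\lambda+j}$. Let $W_{\le i}$ be the dg submodule spanned by the $w_j$ with $j\le i$. Set
$$M(i)=W_{\le i}\quad(i=0,1),\qquad M(s)w_j=w_j,\qquad M(x)w_j=w_{j+1}.$$
Since $(dM(x)-M(x)d)\,w_j=\varepsilon w_j$, this is a dg functor from $\mathcal P$ to dg $\Lambda[\lambda]$-modules.

Its extension to $\mathrm{Perf}\,\mathcal P$ sends $\mathrm{cone}(s)$ to $W_{\le1}/W_{\le0}\cong\Lambda[\lambda]$. It therefore restricts to a $\Lambda$-linear functor $\mathcal N\to\mathrm{Perf}\,\Lambda[\lambda]$. Let $M_0$ and $M_1$ be the specializations of $M$ at $\lambda=0$ and $\lambda=1$. By (I2),
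$$G(M_0|_{\mathcal N})=G(M_1|_{\mathcal N}).$$

The formula $w_j\mapsto w_{j-1}$ commutes with $d$, $s$ and $x$, and defines an injective natural transformation $M_0\to M_1$. Its cokernel takes the value $\Lambda w_i$ at the object $i$. On this cokernel, $s$ acts by zero and $x$ sends $w_0$ to $w_1$. So the cokernel is $\rho$. By additivity,
$$G(\rho\iota)=G(M_1|_{\mathcal N})-G(M_0|_{\mathcal N})=0.$$

*Step 3.* Suppose $G(k)=0$. By (1), $G(\iota)$ is an equivalence, so $G(\rho)=0$. Since $\rho$ has a section, $G(\Lambda)=0$. ∎

*Proof in characteristic $p$.* Let $\Gamma_n$ be the subalgebra of the divided power algebra spanned by the $z^{(i)}$ with $i<p^n$, placed in degree $0$. Put $\Lambda_n=\Lambda\otimes\Gamma_n$, with $dz^{(i)}=\varepsilon z^{(i-1)}$.

As a $\Lambda$-module, $\Lambda_n$ is an iterated extension of $p^n$ copies of $\Lambda$. In $\Lambda_n\otimes_\Lambda\Lambda_n$, the elements
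$$w^{(i)}=\sum_j(-1)^j\,z^{(j)}\otimes z^{(i-j)}\qquad(i<p^n)$$
are closed, multiply as divided powers, and form a basis over the first factor. Give $w^{(i)}$ weight $i$. Lemma 2.5 shows that $\Lambda\to\Lambda_n$ is a $\Lambda$-equivalence.

The augmentation $\operatorname{colim}\Lambda_n\to k$ is a quasi-isomorphism. By (I3), $\Lambda\to k$ is a $\Lambda$-equivalence, hence a cover. ∎

## 4. Invariance under derived structure

A **test ring** is a cdga $(O/g)\otimes_kK$ with zero differential. Here $O$ is a smooth integral $k$-algebra, $g\in O$ may be zero, and $O/g$ is the ordinary quotient. A test ring has no nonzero elements of odd degree.

**Lemma 4.1.** *Let $T=(O/g)\otimes K$ be a test ring and $a\in O$. Form $T[\xi]$ with $|\xi|=1$ and $d\xi=a$. Then $T[\xi]$ has a cover consisting of strict maps of cdgas to test rings.*

*Proof.* There are four cases.

(i) Suppose $g$ divides $a$. Then $T[\xi]=T\otimes\Lambda$ with $\varepsilon=u^{-1}\xi$. The map $T[\xi]\to T$ is a cover, by base change from Proposition 3.1.

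(ii) Suppose $g=0$ and $a\neq0$. Then $T[\xi]\to(O/a)\otimes K$ is a quasi-isomorphism.

(iii) Suppose $g=ab\ne0$. Let $T'=(O\otimes K)[\xi,\eta]$, with $d\xi=a$ and $d\eta=g$. The map $T'\to T[\xi]$, $\eta\mapsto0$, is a quasi-isomorphism. With $\varepsilon=u^{-1}(\eta-b\xi)$ we have $T'=(O\otimes K)[\xi]\otimes\Lambda$. So the composite
$$T'\to(O\otimes K)[\xi]\xrightarrow{\ \sim\ }(O/a)\otimes K$$
is a cover. It kills $\xi$, $\eta$ and $g$, so it factors through $T[\xi]$. Hence $T[\xi]\to(O/a)\otimes K$ is a cover.

(iv) In the remaining case $a$ and $g$ are both nonzero. Apply Lemma 2.6 to the ideal $(a,g)$. We get a cover $\{O\to O_j\}$ by injections into smooth integral algebras, in each of which one of $a,g$ divides the other. Since $g$ is a nonzerodivisor in $O$ and in $O_j$, the base change of this cover is
$$\{T[\xi]\to((O_j/g)\otimes K)[\xi]\}.$$
Compose it with the covers from (i) or (iii). ∎

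**Proposition 4.2.** *Let $T$ be a test ring. Let $A=T[t][v_1,\dots,v_N]$ be a cdga that is free as a graded-commutative $T[t]$-algebra, with $|t|=0$, $dt=0$ and $dv_i\in T[t][v_1,\dots,v_{i-1}]$. Assume:*

$(*)$ *modulo the ideal generated by the odd variables $v_j$, each $dv_i$ is independent of $t$.*

*Then $A\to A/(t-c)$ is a $T$-equivalence for every $c\in k$.*

*Proof.* We use induction on $N$, for all test rings at once. The case $N=0$ is (I2). Let $N>0$. After multiplying $v_1$ by a power of $u$, we may assume $|v_1|\in\{0,1\}$.

Suppose $|v_1|=0$. Then $dv_1=0$, because $T[t]$ has no odd elements. So $T[v_1]$ is a test ring. Over it, $A$ has $N-1$ variables and satisfies $(*)$. By induction our map is a $T[v_1]$-equivalence, hence a $T$-equivalence.

Suppose $|v_1|=1$. Then $(*)$ says that $dv_1\in T$. So $T[v_1]$ is a sub-cdga of $A$, and our map is a map of $T[v_1]$-algebras. Choose a cover $\{T[v_1]\to T_j\}$ as in Lemma 4.1. Each map in it sends $v_1$ to zero, for degree reasons.

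Both $A$ and $A/(t-c)$ are semi-free $T[v_1]$-modules, so their derived base changes to $T_j$ are the naive ones. Thus
$$A\otimes_{T[v_1]}T_j=T_j[t][v_2,\dots,v_N],$$
and this algebra still satisfies $(*)$. By induction, our map becomes a $T_j$-equivalence after base change to each $T_j$. By Lemma 2.2(b) it is a $T[v_1]$-equivalence, hence a $T$-equivalence. ∎

### Degenerating a finite tower

Let $R=k[v_1,\dots,v_N]$ be a finite tower. Put $w(v_i)=\lfloor |v_i|/2\rfloor$ and extend $w$ additively to monomials. If $o(m)$ is the number of odd variables in a monomial $m$, then $|m|=2w(m)+o(m)$.

For a generator $v$, write $dv=\sum c_mm$. Each monomial that occurs has degree $|v|-1$, so
$$w(v)-w(m)=\tfrac12\big(o(m)+1-o(v)\big)\ge0 .$$
Equality holds exactly when $o(m)=0$, and in that case $v$ is odd.

Define $\widetilde R=k[t][v_1,\dots,v_N]$ with differential
$$\tilde dv=\sum c_m\,t^{\,w(v)-w(m)}\,m.$$
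After inverting $t$, this differential is conjugate to $d$ under a rescaling of the variables, so $\tilde d^{\,2}=0$. Every term divisible by $t$ contains an odd variable. Proposition 4.2 therefore applies to $\widetilde R\otimes K$, with $T=K$. By Lemmas 2.4 and 2.2(b),
$$R=\widetilde R/(t-1)\longleftarrow\widetilde R\longrightarrow\widetilde R/t\quad\text{are }k\text{-equivalences.}\tag{2}$$

*Proof of Theorem A(1).* First let $R$ be a finite tower with generators of nonnegative degree. Let $R^{(1)}$ be the subalgebra generated by the variables of degrees $0$ and $1$. If we put $w(t)=1$, then $w$ is a nonnegative weight grading on $\widetilde R$, preserved by $\tilde d$. Its weight-zero part is $R^{(1)}$. Lemma 2.3(a) and (2) give
$$E(R^{(1)})\xrightarrow{\ \sim\ }E(R).\tag{3}$$

Adjoin free variables of degrees $\ge2$ to kill the higher homology of $R$. This gives $R\subset R'$ with $R'\to H_0R$ a quasi-isomorphism. We use polynomial and exterior variables in every characteristic. The algebra $R'$ is a filtered union of finite towers $R_\alpha\supset R$, all with $R_\alpha^{(1)}=R^{(1)}$. By (3) and (I3),
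$$E(R)\simeq\operatorname{colim}E(R_\alpha)\simeq E(R')\simeq E(H_0R).$$

By the same process of killing cycles, any connective cdga has a resolution by a free graded-commutative algebra on generators of nonnegative degree. Such a resolution is a filtered union of finite towers. Both $E$ and $H_0$ commute with filtered colimits, so the general case follows. For a simplicial commutative algebra, apply this to its normalized chain complex. ∎

*Proof of Theorem C.* In $\widetilde R/t$ the even variables are closed, and the differentials of the odd variables are the equations of $Z(R)$. Rescaling the variables by powers of $u$ gives $(\widetilde R/t)\otimes K\cong B\otimes K$, where $B$ is the ordinary Koszul algebra of these equations. Apply (2) and Theorem A(1) to the invariant $E(-\otimes K)$:
$$E(R\otimes K)\simeq E(B\otimes K)\simeq E(\mathcal O(Z(R))\otimes K).$$
Lemma 2.4 now gives the formula.

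In characteristic $0$, every cdga has a cellular cofibrant model, which is a filtered union of finite towers. So the last assertion follows from Corollary B(1), proved in §6. ∎

We will use Theorem A(1) in the following form.

**Corollary 4.3.** *Let $P\to A$ be a map of ordinary commutative $k$-algebras and $W$ a qcqs $P$-scheme. Then*
$$E(\mathrm{Perf}\,A\otimes_P\mathrm{Perf}\,W)\to E(\operatorname{Spec}A\times_{\operatorname{Spec}P}W)$$
*is an equivalence, where the fiber product is the ordinary one.*

*Proof.* By Zariski descent we may take $W=\operatorname{Spec}B$. Apply Theorem A(1) to a cdga model of $A\otimes_PB$. ∎

## 5. Nil-invariance

For $a=(a_1,\dots,a_r)$ with $r\ge1$ and all $a_i\ge1$, let $D_a\subset\mathbb A^r$ be the divisor $x_1^{a_1}\cdots x_r^{a_r}=0$.

Consider triples $(Y,D,S)$, with $Y$ smooth of finite type, $D$ an effective divisor and $S\subset D$ a closed subset. A *theory with supports* assigns to each triple an object $\Phi(Y,D,S)\in\mathcal T$, naturally for étale pullback and for enlarging $S$, such that:

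- for closed $S'\subset S$ there is a natural cofiber sequence
$$\Phi(Y,D,S')\to\Phi(Y,D,S)\to\Phi(Y\setminus S',D\setminus S',S\setminus S');$$
- pullback along an étale map that is an isomorphism over $S$ is an equivalence.

Such a theory satisfies Zariski descent.

**Lemma 5.1.** *Let $\Phi$ be a theory with supports. Suppose $\Phi(\mathbb A^r\times S,\,D_a\times S,\,0\times S)=0$ for all $a$ and all smooth affine $S$. Then $\Phi(Y,D,D)=0$ whenever $D_{\rm red}$ is an snc divisor.*

*Proof.* Working locally, we may assume that $Y$ is affine, with étale coordinates $x:Y\to\mathbb A^n$ in which $D$ is defined by a monomial. Stratify $D$ according to which variables of this monomial vanish.

By localization and excision it suffices to treat one stratum $S$, after inverting the variables of the monomial that do not vanish on it. So we may assume $S=V(x_1,\dots,x_r)$ and $D=V(x_1^{a_1}\cdots x_r^{a_r})$. We must show $\Phi(Y,D,S)=0$.

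We use the construction from the proof of purity in [MV]. The remaining coordinates give an étale map $S\to\mathbb A^{n-r}$. In $Y\times_{\mathbb A^n}(\mathbb A^r\times S)$, the locus $x_1=\dots=x_r=0$ is $S\times_{\mathbb A^{n-r}}S$. The diagonal is open and closed in this locus. Remove the rest of the locus.

The resulting scheme is étale over $Y$ and over $\mathbb A^r\times S$. The two projections are isomorphisms over $S$ and over $0\times S$, and the pullbacks of $D$ and $D_a\times S$ agree. Excision finishes the proof. ∎

**Lemma 5.2.** *If $D$ is an effective divisor with snc support on a smooth scheme, then $E(D)\simeq E(D_{\rm red})$.*

*Proof.* Apply Lemma 5.1 to
$$\Phi(Y,D,S)=\operatorname{cofib}\big(E(\mathrm{Perf}_S\,D)\to E(\mathrm{Perf}_S\,D_{\rm red})\big).$$
For $J\subset\{1,\dots,r\}$, let $V_J\subset D_a\times S$ be the open subscheme where the $x_j$, $j\in J$, are invertible. The $V_{\{j\}}$ cover the complement of $0\times S$. By localization and Zariski descent, it suffices to show $E(V_J)\simeq E((V_J)_{\rm red})$ for every $J$, including $J=\varnothing$.

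If $J=\{1,\dots,r\}$, both schemes are empty. Otherwise, give weight $1$ to the $x_i$ with $i\notin J$. The two coordinate rings then have the same weight-zero part, namely $\mathcal O(S)[x_j^{\pm1}:j\in J]$. Apply Lemma 2.3(a). ∎

*Proof of Theorem A(2).* By Zariski descent and (I3), we may assume $X=\operatorname{Spec}P/I$, with $P$ a polynomial ring in finitely many variables and $I\ne0$. Put $J=\sqrt I$ and consider the $P$-invariant
$$G(\mathcal B)=\operatorname{cofib}\big(E(P/I\otimes_P\mathcal B)\to E(P/J\otimes_P\mathcal B)\big).$$
Choose $Y$ as in Lemma 2.6 for the ideals $I$ and $J$. By Corollary 4.3,
$$G(Y)=\operatorname{cofib}\big(E(V(I\mathcal O_Y))\to E(V(J\mathcal O_Y))\big).$$
These two divisors have the same snc support, so $G(Y)=0$ by Lemma 5.2. Hence its retract $G(P)$ is zero. ∎

## 6. Descent

*Proof of Theorem A(3).* Nisnevich descent is already known, so it remains to treat abstract blow-up squares. By (I3) and noetherian approximation, we may assume that all schemes are of finite type over $k$.

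Write $E(X,Z)$ for the fiber of $E(X)\to E(Z)$. By Theorem A(2) it depends only on the reduced schemes. Call a proper map $\pi:X'\to X$ that is an isomorphism over $X\setminus Z$ *good* if $E(X,Z)\to E(X',\pi^{-1}Z)$ is an equivalence. We must show that every such map is good. The reduction to closed immersions in Steps 2 and 3 follows [KST] and [Kh].

*Step 1: closed immersions are good.* By Zariski descent and nil-invariance, it suffices to show that $E$ sends
$$\begin{matrix}P/(I_1\cap I_2)&\to&P/I_1\\ \downarrow&&\downarrow\\ P/I_2&\to&P/(I_1+I_2)\end{matrix}$$
to a cartesian square. Here $P$ is a polynomial ring and $I_1,I_2$ are nonzero ideals.

Let $G(\mathcal B)$ be the total cofiber obtained by tensoring this square with $\mathcal B$ over $P$ and applying $E$. This is a $P$-invariant. Choose $Y$ as in Lemma 2.6 for $I_1$, $I_2$ and $I_1+I_2$. All three ideals become invertible, so locally on $Y$ one of $I_1\mathcal O_Y$, $I_2\mathcal O_Y$ contains the other.

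Suppose that $I_1\mathcal O_V\subset I_2\mathcal O_V$ on an open subset $V$. After ordinary base change to $V$, the bottom arrow of the square is an isomorphism and the top arrow has nilpotent kernel. So $G(V)=0$, by Corollary 4.3 and Theorem A(2). The other inclusion is symmetric. Hence $G(Y)=0$, and therefore $G(P)=0$.

*Step 2: blow-ups of ideals with zero set $Z$ are good.* We may assume that $X=\operatorname{Spec}A$ and that the ideal is $(f_1,\dots,f_r)$. These elements define a map $X\to\mathbb A^r$.

Every $k[x_1,\dots,x_r]$-invariant sends the blow-up square of $0\in\mathbb A^r$ to a cartesian square. This is Thomason's blow-up formula. Indeed, the quotients $\mathrm{Perf}(\mathrm{Bl}_0\mathbb A^r)/\mathrm{Perf}(\mathbb A^r)$ and $\mathrm{Perf}(\mathbb P^{r-1})/\mathrm{Perf}(k)$ have finite $k[x]$-linear filtrations, and restriction induces equivalences on their graded pieces [CHSW, §1].

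Apply this to the invariant $E(A\otimes_{k[x]}-)$. By Corollary 4.3, the map $X\times_{\mathbb A^r}\mathrm{Bl}_0\mathbb A^r\to X$ is good. The blow-up of $X$ is a closed subscheme of this fiber product, and equals it over $X\setminus Z$. So the blow-up is good by Step 1.

*Step 3: the general case.* By Raynaud–Gruson [RG, Cor. 5.7.12], some blow-up $X''\to X$ with center supported in $Z$ factors through $X'$. Multiplying its ideal by the ideal of $Z$, we may assume that the center has zero set exactly $Z$.

Apply the same argument to $X''\to X'$. We obtain
$$X'''\to X''\to X'\to X,$$
where $X''\to X$ and $X'''\to X'$ are good by Step 2. By the two-out-of-six property of equivalences, $X'\to X$ is good. ∎

*Proof of Theorem A(4).* We use [EHIK, Thm. A]. It says that a finitary cdh sheaf of spectra on $k$-schemes satisfies Milnor excision if it sends the square
$$\begin{matrix}V&\to&V_{\mathfrak p}\\ \downarrow&&\downarrow\\ V/\mathfrak p&\to&\kappa(\mathfrak p)\end{matrix}$$
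to a cartesian square, for every henselian valuation ring $V$ over $k$ and every prime $\mathfrak p$.

An element $f\notin\mathfrak p$ acts bijectively on $\mathfrak p$. Hence base change along $V\to V/\mathfrak p$ is an equivalence on perfect complexes supported on $f=0$. By localization, the square with $V[1/f]$ and $(V/\mathfrak p)[1/f]$ in the right column is sent to a cartesian square. Take the colimit over $f$. ∎

*Proof of Corollary B.* (1) By Zariski descent we may assume $X=\operatorname{Spec}P/I$, with $P$ a polynomial ring and $I\neq0$. By Lemma 2.6, Corollary 4.3 and Lemma 5.2, $E(X)$ is a retract of $E(D)$ for a reduced snc divisor $D$. By Step 1 above, $E(D)$ is a finite limit of values of $E$ on intersections of components of $D$. These intersections are smooth, so [TV, Thm. 2.1] applies to them. Finally, motives of smooth projective varieties are dualizable, and dualizable objects form a thick subcategory.

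(2) Sosnilo [So] proved that $F/\ell$, and $F[1/p]$ in characteristic $p$, satisfy (I2). They clearly satisfy the other three conditions. ∎

## 7. The Gysin triangle

We use the standard localization and excision properties of $\mathrm{Coh}$. For derived schemes see [Ga, §4].

*Proof of Theorem D.* By localization, we must show that $E(\mathrm{Coh}\,Z)\to E(\mathrm{Perf}_Z\,X)$ is an equivalence. Both sides satisfy Zariski descent. So assume that $X=\operatorname{Spec}P$ is integral and that $Z$ is defined by a regular sequence $f_1,\dots,f_r$ with $r\ge1$.

For a smooth $k$-scheme $Y$ over $X$, let $Z_Y$ be the *derived* zero locus of $f$ on $Y$. Thus $\mathrm{Coh}\,Z_Y$ consists of the modules over the Koszul algebra of $f$ that are perfect over $\mathcal O_Y$. Put
$$\Psi(Y)=\operatorname{cofib}\big(E(\mathrm{Coh}\,Z_Y)\to E(\mathrm{Perf}_{Z_Y}Y)\big).$$

Choose $\pi:Y\to X$ and $Q$ as in Lemma 2.6 for the ideal $(f)$. The functors $\pi^*$ and $\pi_*(Q\otimes-)$ act compatibly on the two categories in this formula. Their composite is tensoring with $\pi_*Q$, which $E$ inverts. So $\Psi(X)$ is a retract of $\Psi(Y)$. It suffices to show that $\Psi$ vanishes on all sufficiently small affine open subsets $V\subset Y$.

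On such a $V$, one of the $f_i$, say $f_1$, divides the others. Let $D\subset V$ be its divisor. After a change of generators, the Koszul algebra is quasi-isomorphic to $\mathcal O(D)\otimes_kA$. Here $A$ is an exterior algebra on $r-1$ closed generators of degree $1$.

The external product $\mathrm{Coh}\,D\otimes_k\mathrm{Coh}\,A\to\mathrm{Coh}\,Z_V$ is fully faithful. It is essentially surjective, because each object is an iterated extension of its homology modules. Moreover $\mathrm{Coh}\,A=\mathrm{Perf}\,\mathrm{REnd}_A(k)$. By Lemma 2.3(b), pushforward gives $E(\mathrm{Coh}\,D)\simeq E(\mathrm{Coh}\,Z_V)$.

It remains to apply Lemma 5.1 to
$$\Phi(Y,D,S)=\operatorname{cofib}\big(E(\mathrm{Coh}_S\,D)\to E(\mathrm{Perf}_S\,Y)\big).$$
For the triple $(\mathbb A^r\times S,\,D_a\times S,\,0\times S)$, both categories are generated by $\mathcal O_{0\times S}$, since $S$ is smooth and affine. The endomorphism algebra of this generator is $\mathcal O(S)\otimes\mathrm{REnd}_B(k)$, with $B=k[x]/(x^a)$ in the first category and $B=k[x]$ in the second. By Lemma 2.3(b), pushforward from $S$ identifies the value of $E$ on each category with $E(S)$. So $\Phi$ vanishes on these triples. ∎

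## 8. Imperfect fields

We use that $\mathrm U$ is symmetric monoidal and that $\mathrm{Hom}(\mathbf 1,\mathrm U(\mathcal C))=KH(\mathcal C)$ [Ta]. The argument is inspired by the use of trace-class functors in [Ef].

*Proof of Proposition E.* Put $L=k[x]/(x^p-a)$ and $A=k[x]/(x^p-a)^2$. Then
$$B:=L\otimes_kA=L[w]/w^{2p},\qquad w=x-a^{1/p}.$$
The external product identifies $\mathrm{Perf}\,L\otimes_k\mathrm{Coh}\,A$ with a thick subcategory of $\mathrm{Coh}\,B$. This subcategory contains $L\otimes_kL=B/w^p$.

Consider the evident map of two-term complexes
$$[\,B/w^p\xrightarrow{w}B/w^{p+1}\,]\longrightarrow[\,B/w^p\xrightarrow{w}B/w^p\,].$$
Its source is quasi-isomorphic to $\Delta:=B/w$, and it is an isomorphism on $H_0$. So $\Delta$ is a direct summand of the target. Hence $\Delta$ belongs to $\mathrm{Perf}\,L\otimes_k\mathrm{Coh}\,A$.

Tensor product over $A$ gives a pairing $\mathrm{ev}:\mathrm{Coh}\,A\otimes_k\mathrm{Perf}\,A\to\mathrm{Perf}\,k$. The composite
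$$\mathrm{Perf}\,A\xrightarrow{\Delta\otimes\mathrm{id}}\mathrm{Perf}\,L\otimes\mathrm{Coh}\,A\otimes\mathrm{Perf}\,A\xrightarrow{\mathrm{id}\otimes\mathrm{ev}}\mathrm{Perf}\,L$$
is base change along $A\to L$.

Suppose that $\mathrm U$ inverts this functor. Put $M=\mathrm U(L)$ and $N=\mathrm U(\mathrm{Coh}\,A)$. We then have maps $\mathbf 1\to M\otimes N$ and $N\otimes M\to\mathbf 1$ whose composite $M\to M\otimes N\otimes M\to M$ is the identity. Thus the identity of $M$ comes from a map $\mathbf 1\to M\otimes M^\vee$, and $M$ is dualizable.

Let $I$ be the fiber of $\mathbf 1\to M$. Since $L\otimes_kL=L[w]/w^p$, the homotopy in Lemma 2.3(a) gives $M\otimes I=0$. The object $M^\vee$ is a retract of $M^\vee\otimes M\otimes M^\vee$, so $M^\vee\otimes I=0$ as well. Therefore every map $M\to\Sigma I$ is zero, and $\mathbf 1\to M$ has a section.

It follows that $KH_1(k)=k^\times\to L^\times=KH_1(L)$ is surjective. This is false. ∎
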